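\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\N}{\mathrm{N}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\defi}{\mathrm{def}}
\newcommand{\depth}{\mathrm{depth}}
\newcommand{\XA}{\mathbb{A}}
\newcommand{\XB}{\mathbb{B}}
\newcommand{\XT}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\confA}{$\mathbf{(\diamond1)}$}
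\newcommand{\confB}{$\mathbf{(\diamond2)}$}

\title{The Approximate Loebl--Koml\'os--S\'os Conjecture:\\
A short proof without regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi proved, in four
papers, that if $k$ is large in terms of $\alpha>0$ and a
$(\frac12+\alpha)$-fraction of the vertices of a graph $G$ have degree at least
$(1+\alpha)k$, then all trees on $k$ vertices are subgraphs of $G$. We give a
short and self-contained proof of their theorem. It uses neither the regularity
lemma nor the sparse decomposition. We cut the tree into pieces of constant size,
and use a fractional matching of $G$ to lay out disjoint copies of these pieces
before the embedding starts. The embedding itself is then greedy.
\end{abstract}

\section{Introduction}

The following conjecture asks which trees are forced by the median degree of a
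graph.

\begin{conjecture}[Loebl, Koml\'os and S\'os, see~\cite{EFLS}]\label{conj}
If at least half of the vertices of a graph $G$ have degree at least $k-1$, then
every tree on $k$ vertices is a subgraph of $G$.
\end{conjecture}

Write $n$ for the order of $G$. The case $k\approx n/2$ was solved approximately
by Ajtai, Koml\'os and Szemer\'edi~\cite{AKS}, and exactly for large $n$ by
Zhao~\cite{Zhao}. For large $k$ linear in $n$, Piguet and Stein~\cite{PS}
obtained an approximate solution, and Cooley~\cite{Coo} and Hladk\'y and
Piguet~\cite{HP} an exact one. These proofs use the regularity lemma, which says
nothing about sparse graphs. Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and
Szemer\'edi~\cite{I,II,III,IV} removed the relation between $k$ and $n$ from the
approximate result. We give a new proof of their theorem.

\begin{theorem}[Main result]\label{thm:main}
Given $\alpha>0$, there is a number $k_0$ with the following property. Let
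$k>k_0$, and let $G$ be a graph on $n$ vertices, at least $(\frac12+\alpha)n$ of
which have degree at least $(1+\alpha)k$. Then every tree on $k$ vertices is a
subgraph of $G$.
\end{theorem}

The original proof, which is the only one we know of, takes about 200 pages. It
decomposes $G$ into vertices of huge degree, regular pairs, an expander and an
avoiding set, finds one of ten configurations in this decomposition, and embeds
the tree in each of them. Two later developments are related. Pokrovskiy's
hyperstability theorem~\cite{Pok} reduces sparse tree embedding problems to dense
ones (see also~\cite{DPRS}), but only for trees of bounded degree. The
Erd\H{o}s--S\'os Conjecture now has a short proof, found by GPT-6 Astra
(see~\cite{RS,Wood}). It does not apply directly, as a graph in
Theorem~\ref{thm:main} can have average degree close to $3k/4$. We use neither
result.

Our proof runs as follows. In Section~\ref{sec:trees} we delete a small fraction
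of the vertices of the tree, so that the remaining pieces have \emph{constant}
size. There are then only boundedly many kinds of pieces. In
Section~\ref{sec:conf} we take an optimal fractional matching of $G$ with edge
weights $O(1/k)$, and read off one of two configurations from the dual linear
program. In Section~\ref{sec:embed} we turn the fractional matching into disjoint
copies of the pieces, in such a way that each relevant vertex of $G$ sees enough
copies of each kind. This step does the job of regular pairs, and it is
indifferent to whether $G$ is locally dense or expanding. The pieces not treated
in this way are placed greedily. Section~\ref{sec:proof} puts the parts together.

Several ideas are borrowed. The cutting of the tree is a simplified form of the
fine partitions in~\cite{PS,HP,IV}. Our two configurations, and the counting
which yields them, are modelled on the two matching structures that Piguet and
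Stein~\cite{PS} found in the cluster graph; fractional matchings in the cluster
graph are used in~\cite{DPRS}. From~\cite{I,II,III,IV} we take the passage to an
edge-minimal graph, the special treatment of huge degrees, the cleaning by
repeated deletion, and the use of a random splitting to save room for end shrubs.
Almost perfect tree packings of regular graphs are due to Kelmans, Mubayi and
Sudakov~\cite{KMS}, and building tree tilings from matchings between the parts of
a random partition is a known method~\cite{BFKL,DHZ}. What appears to be new is
that a weighted form of this method (Lemma~\ref{lem:tiles}), together with a
peeling argument (Lemma~\ref{lem:peel}), replaces the whole sparse decomposition.

\section{Notation and preliminaries}

\subsection{General notation}\label{ssec:not}

The host graph is $G$, with vertex set $V\neq\emptyset$ and $n=|V|$. Degrees and
neighbourhoods without a subscript refer to $G$. For $X,Y\subseteq V$, possibly
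overlapping, let $\deg(x,Y):=|\N(x)\cap Y|$, $e(X,Y):=\sum_{x\in X}\deg(x,Y)$ and
$\vol(X):=\sum_{x\in X}\deg(x)$. For a function $f$ on $V$ and a $V\times V$
matrix $Q$, we write $f(X)$ and $Q(X,Y)$ for the sums over $X$ and over
$X\times Y$. The number of vertices in a family $\cS$ of disjoint trees is
$v(\cS)$. The \emph{depth} of a vertex in a rooted tree is its distance from the
root. Isomorphisms of rooted trees preserve roots.

Theorem~\ref{thm:main} gets stronger as $\alpha$ decreases, so we assume
$\alpha\le\frac15$. Set
\[
\eps:=\frac{\alpha}{20}\le\frac1{100},\qquad K:=(1+10\eps)k,\qquad
k^*:=(1+5\eps)k .
\]
Note that
\begin{equation}\label{eq:K}
(1-4\eps)K\ge k^* .
\end{equation}
A constant $\gamma\in(0,\eps^3]$, depending only on $\eps$, will be fixed in the
proof of Lemma~\ref{lem:rough}. Set
\[
\delta:=\frac{\gamma^2\eps^3}{10},\qquad s:=\Big\lceil\frac{10}{\eps\delta}\Big\rceil .
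\]
Throughout, $k$ is sufficiently large in terms of $\alpha$. The symbols $O(\cdot)$
and $o(\cdot)$ refer to $k\to\infty$ with $\alpha$ fixed. They are uniform in
everything else, and in particular in $n$.

Besides Hall's theorem and linear programming duality, we use only the next two
facts. For the second, see~\cite{AS}.

\begin{fact}[Hoeffding's inequality~\cite{Hoe}]\label{fact:hoeffding}
A sum of at most $k$ independent random variables with values in $[0,1]$ differs
from its mean by more than $a>0$ with probability at most $2\exp(-2a^2/k)$.
\end{fact}

\begin{fact}[Lov\'asz Local Lemma]\label{fact:LLL}
Consider finitely many events, each of probability at most $p$, and each mutually
independent of all but at most $d$ of the others. If $\mathrm{e}p(d+1)\le1$, then
with positive probability none of them occurs.
\end{fact}

\subsection{Tidy graphs}

The sets of \emph{large}, \emph{small} and \emph{huge} vertices of $G$ are
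\[
L:=\{v:\deg(v)>K\},\qquad S:=V\sm L,\qquad H:=\{v:\deg(v)>k/\gamma\}\subseteq L .
\]

\begin{definition}[\bf tidy graph]
The graph $G$ is \emph{tidy} if
\begin{enumerate}[\rm(T1)]
\item $|L|-|S|\ge2\eps n$,
\item every edge has an end whose degree lies in $(K,2k]$,
\item every vertex has degree at least $\eps k$, and
\item $V$ can be ordered so that each vertex has fewer than $k$ earlier
neighbours.
\end{enumerate}
\end{definition}

By (T2), every neighbour of a vertex of $S\cup H$ is large and has degree at most
$2k$. In particular, $S$ is independent. By (T4) we have $\vol(V)\le2kn$, and so
$|H|\le2\gamma n$.

\begin{lemma}\label{lem:tidy}
Suppose that a graph $G_0$ satisfies the hypothesis of Theorem~\ref{thm:main},
and that some tree $T$ on $k$ vertices is not a subgraph of $G_0$. Then $G_0$ has
a tidy subgraph.
\end{lemma}

\begin{proof}
Let $\psi(d):=-1$ for $d\le K$, let $\psi(d):=1$ for $d\ge(1+\alpha)k$, and let
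$\psi$ be linear in between, where its slope is $1/(5\eps k)$. For a graph $G$
put $\Psi(G):=\sum_v\psi(\deg_G(v))$. Choose $G\subseteq G_0$ with $\Psi(G)$
maximum and, subject to this, with fewest edges.

We have $|L|-|S|\ge\Psi(G)\ge\Psi(G_0)\ge2\alpha|V(G_0)|$, so $G$ is non-empty
and satisfies (T1). An edge violating (T2) could be deleted without changing
$\Psi$. Deleting a small vertex $v$ increases $\Psi$ by at least
$1-\deg(v)/(5\eps k)$, which gives (T3). Finally, a graph of minimum degree at
least $k$ contains $T$, by greedy embedding. So every non-empty subgraph of $G$
has a vertex of degree less than $k$, and (T4) follows.
\end{proof}

\subsection{Random splitting}

Since $n$ is not bounded in terms of $k$, we use the Local Lemma in place of a
union bound.

\begin{lemma}\label{lem:split}
Let $G$ be tidy and let $\Lambda=O(1)$. Give the vertices independent random
labels from a set of size at most $\Lambda$, the labels of huge vertices being
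deterministic. Let $V_i$ be the set of vertices with label $i$. Suppose that at
each vertex $x$ we are given at most $\Lambda$ \emph{test functions}
$f:\N(x)\to[0,\Lambda]$. Then, with positive probability, for all such $x$, $f$
and $i$ the sum $f(\N(x)\cap V_i)$ differs from its mean by $o(\deg(x))$.
\end{lemma}

\begin{proof}
Partition each $\N(x)$ into $\lceil\deg(x)/k\rceil$ blocks of size at most $k$.
By (T3), this is at most $2\deg(x)/(\eps k)$ blocks. Call a block $C$ at $x$
\emph{bad} if $f(C\cap V_i)$ differs from its mean by more than $\Lambda k^{2/3}$
for some test function $f$ at $x$ and some $i$. By Fact~\ref{fact:hoeffding},
this has probability at most $2\Lambda^2\exp(-2k^{1/3})$. The event depends only
on the labels in $C\sm H$, and a vertex outside $H$ lies in at most $k/\gamma$
blocks. So Fact~\ref{fact:LLL} applies with $d=k^2/\gamma$. If no block is bad,
then each error at $x$ is at most $2\Lambda\eps^{-1}k^{-1/3}\deg(x)$.
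\end{proof}

\section{Trees}\label{sec:trees}

Let $T$ be a rooted tree, and let $W\subseteq V(T)$ contain the root. As
in~\cite{IV}, we call the components of $T-W$ \emph{shrubs}. Each shrub is rooted
at its vertex closest to the root of $T$. The parent of this vertex lies in $W$,
and is the \emph{seed} of the shrub. An \emph{end shrub} is one that has no
neighbour in $W$ other than its seed.

\begin{lemma}\label{lem:tree}
Every rooted tree $T$ on $k$ vertices has a vertex set $W=W_A\cup W_B$ containing
the root, where $W_A$ and $W_B$ lie in opposite colour classes of $T$, and a
partition $\cS_0\cup\cS_A\cup\cS_B$ of the shrubs, such that
\begin{enumerate}[\rm(a)]
\item $|W|<\eps\delta k/2$, and every shrub has at most $s$ vertices,
\item no shrub in $\cS_0$ has a neighbour in $W_B$,
\item $\cS_A$ and $\cS_B$ consist of end shrubs with seeds in $W_A$ and in $W_B$,
respectively, and
\item $v(\cS_B)\le v(\cS_A)$.
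\end{enumerate}
\end{lemma}

\begin{proof}
While more than $s$ vertices remain, take a deepest vertex with at least $s$
remaining proper descendants, put it in $W'$, and delete it together with its
descendants. At the end, add the root to $W'$. Then $|W'|\le k/s+1$, and the
components of $T-W'$ have at most $s$ vertices.

Call a component of $T-W'$ \emph{internal} if it contains the parent of a vertex
of $W'$. There are at most $|W'|$ internal components, and they send at most
$2|W'|$ edges to $W'$ in total. The other components are end shrubs. Divide them
into $\cS_A$ and $\cS_B$ according to the colour, $A$ or $B$, of their seeds,
naming the colours so that (d) holds.

Obtain $W$ from $W'$ by adding each vertex of an internal component that has a
neighbour of colour $B$ in $W'$. The added vertices have colour $A$. Hence the
family $\cS_0$ of shrubs contained in internal components satisfies (b). Finally,
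$|W|\le3|W'|\le 3k/s+3<\eps\delta k/2$.
\end{proof}

We record a consequence of (b) and (c). If a vertex $u$ of a shrub has a child in
$W$, then both this child and the seed of the shrub lie in $W_A$. Therefore $u$
has even depth in its shrub.

\section{Configurations}\label{sec:conf}

In this section $G$ is a tidy graph.

\subsection{Spread matchings}

\begin{definition}[\bf spread matching]
A \emph{spread matching} is a $V\times V$ matrix $Q$ with entries in
$[0,\frac1{\eps k}]$ such that $Q(u,v)=0$ unless $uv$ is an edge of $G-H$, and
such that all the sums $\row_Q(v):=Q(v,V)$ and $\col_Q(v):=Q(V,v)$ are at
most~$1$.
\end{definition}

We do not require $Q$ to be symmetric. We shall work with two spread matchings,
$Q$ and $M$, one for each of our two ways of embedding shrubs. The first way can
attach shrubs of total order about $\row_Q(\N(x))$ to a vertex $x$. The
corresponding quantity for the second way is defined next.

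\begin{definition}[\bf capacity]
Let $M$ be a spread matching which vanishes outside $S\times L$. Put
$\rho(v):=M(v,V)$ for $v\in S$, and $\rho(v):=1$ for $v\in L$. A set $C$ is
\emph{$M$-free} if $M(C,C)=0$. The \emph{capacity} of a vertex $x$ is
\[
\capa(x):=\max\{\rho(C): C\subseteq\N(x)\text{ is $M$-free}\}.
\]
\end{definition}

Given $Q$ and $M$, we write
\begin{align*}
\XT&:=\{x\in L:\row_Q(\N(x))\ge k^*+2\eps^3\deg(x)\},\\
\XA&:=\{x\in\XT:\capa(x)\ge(1-2\eps)\deg(x)\},\\
\XB&:=\{x\in L:\capa(x)\ge\tfrac12(1-2\eps)\deg(x)\}.
\end{align*}

\subsection{The rough structure}

\begin{lemma}\label{lem:rough}
There are $Q$ and $M$ as above such that $\XT$ spans at least $\gamma kn$ edges,
or $e(\XA,\XB\sm\XT)\ge\gamma kn$.
\end{lemma}

\begin{proof}
Put $w:=2$ on $S$ and $w:=1$ on $L\sm H$. Let $P$ be a symmetric spread matching
which maximizes $\sum_{v\notin H}w(v)\row_P(v)$. Call $v$ \emph{saturated} if
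$\row_P(v)=1$.

We regard this as a linear program with one variable for each edge of $G-H$. Its
dual has variables $\lambda_v,\mu_{uv}\ge0$ and constraints
$\lambda_u+\lambda_v+\mu_{uv}\ge w(u)+w(v)$, and it minimizes
$\sum\lambda_v+\sum\mu_{uv}/(\eps k)$. Take an optimal dual solution, and set
$z(v):=w(v)-\lambda_v$ for $v\notin H$. Complementary slackness gives the
following.
\begin{enumerate}[(P1)]
\item We have $z(v)\le w(v)$, with equality if $v$ is not saturated.
\item If $P(u,v)>0$, then $z(u)+z(v)\ge0$.
\item If $uv$ is an edge of $G-H$ with $z(u)+z(v)>0$, then $P(u,v)=1/(\eps k)$.
Hence each vertex lies in at most $\eps k$ such edges.
\end{enumerate}
Define the following subsets of $V\sm H$:
\[
I:=\{v:z(v)=2\},\qquad X:=\{v\in L\sm H:z(v)=1\},\qquad Y:=\{v:z(v)\le-2\}.
\]
By (P1) we have $I\subseteq S$, and all vertices outside $H\cup I\cup X$ are
saturated. In particular, the vertices of $Y$ are saturated, and by (P2) they
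send all their weight to $I$. So $P(I,Y)=|Y|$, and $Y\subseteq L$ because $S$ is
independent. Write
\[
S^\circ:=S\sm I,\qquad L^+:=L\sm Y,\qquad L^\circ:=L^+\sm H\supseteq X .
\]
By (P3), and since $H$ has no neighbours in $S$,
\begin{equation}\label{eq:fewI}
\deg(x,I)\le\eps k\quad\text{for every }x\in L^+ .
\end{equation}

Let $M$ agree with $P$ on $(S^\circ\times L^\circ)\cup(I\times Y)$ and vanish
elsewhere. The vertices of $S^\circ$ are saturated and send all their weight to
$L^\circ$. Thus $\rho=1$ outside $I$, and $\rho(I)=|Y|$.

To define $Q$, take the order from (T4). Each $v\in L$ has more than
$K-k=10\eps k$ later neighbours. Put $D(v,u):=1/k$ for $\lceil\eps k\rceil$ of
these neighbours $u$, and let all other entries of the matrix $D$ be zero. Then
$\eps\le D(v,V)\le1$ for $v\in L$, and all column sums of $D$ are at most $1$.
Let $Q$ be the matrix $(1-\eps)P+\eps D$ with the rows and columns indexed by $H$
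set to zero. This is a spread matching.

\begin{claim}\label{cl:B}
We have $L^+\subseteq\XB$ and $e(L^+,\XB)\ge\eps kn$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:B}]
For $y\in L$ put
\[
\defi(y):=\sum_{v\in\N(y)\cap I}(1-\rho(v)),\qquad
\sigma(y):=\deg(y,L^+)-\deg(y,S^\circ).
\]
Of the two sets $\N(y)\cap L^+$ and $\N(y)\cap S^\circ$ take the one with larger
$\rho$-weight, and do the same for $\N(y)\cap Y$ and $\N(y)\cap I$. The union of
the two chosen sets is $M$-free. Hence
\[
2\,\capa(y)\ge\rho(\N(y))+|\sigma(y)|=\deg(y)-\defi(y)+|\sigma(y)| .
\]
Together with~\eqref{eq:fewI}, this shows that $L^+\subseteq\XB$. It also shows
that $\sigma(y)-\defi(y)<0$ for $y\in Y\sm\XB$. For $y\in Y\cap\XB$ we use the
trivial bound $\sigma(y)-\defi(y)\le\deg(y,L^+)$. We get
\begin{align*}
e(L^+,\XB)&\ge e(L^+,L^+)+\sum_{y\in Y}\big(\sigma(y)-\defi(y)\big)\\
&=\vol(L^+)-e(L^+,I)-e(L,S^\circ)-\sum_{v\in I}(1-\rho(v))\deg(v,Y)\\
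&\ge K|L^+|-\eps kn-K|S^\circ|-K(|I|-|Y|)\\
&=K(|L|-|S|)-\eps kn ,
\end{align*}
which is at least $\eps kn$ by (T1).
\end{proof}

\begin{claim}\label{cl:A}
The following implications hold.
\begin{enumerate}[\rm(i)]
\item If $x\in H$ and $D(\N(x),H)\le\frac\eps2\deg(x)$, then $x\in\XA$.
\item If $x\in X$ and $\deg(x,H)\le\eps\deg(x)$, then $x\in\XA$.
\item If $x\in L^\circ$ and $\deg(x,H\cup X)\le\eps\deg(x)$, then $x\in\XT$.
\item If $x\in L^\circ$ and $\deg(x,L^+)\le\eps\deg(x)$, then $x\in\XA$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:A}]
In (i) we have $\N(x)\subseteq L\sm H$. So $\capa(x)=\deg(x)$, and
\[
\row_Q(\N(x))\ge\eps\big(D(\N(x),V)-D(\N(x),H)\big)\ge\tfrac12\eps^2\deg(x)
\ge k^*+2\eps^3\deg(x),
\]
where the last step uses $\deg(x)>k/\gamma\ge k/\eps^3$.

In (ii), (iii) and (iv), consider respectively the set
\[
\{v\notin H:z(v)\le-1\},\qquad V\sm(H\cup X\cup I),\qquad S^\circ\cup Y .
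\]
It contains at least $(1-2\eps)\deg(x)$ neighbours of $x$, by (P3) in case (ii)
and by~\eqref{eq:fewI} in the other two cases. All its vertices are saturated. So
\[
\row_Q(\N(x))\ge(1-3\eps)\deg(x)\ge k^*+\eps\deg(x)
\]
by~\eqref{eq:K}, and $x\in\XT$. Moreover, the first set is $M$-free by (P2), the
third is $M$-free by the definition of $M$, and $\rho=1$ on both. So $x\in\XA$ in
cases (ii) and (iv).
\end{proof}

Suppose now that the lemma fails for our $Q$ and $M$. Call a quantity
\emph{negligible} if it is at most $\gamma kn$ times a factor that depends on
$\eps$ but not on $\gamma$. Then $e(\XT,\XT)$ is negligible, and so is
$e(\XA,\XB)$, as $\XA\subseteq\XT$. We shall use two simple rules. First, if
$\vol(Z\sm\XA)$ is negligible, then so is $e(Z,\XB)$, and hence also
$e(Z,L^\circ)$. Second, if $e(Z,L^\circ)$ is negligible, then the vertices
$x\in L^\circ$ with $\deg(x,Z)>\eps\deg(x)$ have negligible volume.

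Neighbours of huge vertices have degree at most $2k$, so
\[
\sum_{x\in H}D(\N(x),H)\le2k\,D(V,H)\le2k|H|\le4\gamma kn .
\]
We now apply the four parts of Claim~\ref{cl:A} in turn.
\begin{itemize}
\item By (i), $\vol(H\sm\XA)\le8\gamma kn/\eps$. So $e(H,\XB)$ is negligible.
\item Then, by (ii), $\vol(X\sm\XA)$ is negligible, and so is $e(X,\XB)$.
\item Then, by (iii), $\vol(L^\circ\sm\XT)$ is negligible. So are
$e(L^\circ,L^\circ)\le e(\XT,\XT)+2\vol(L^\circ\sm\XT)$ and
$e(L^+,L^\circ)=e(L^\circ,L^\circ)+e(H,L^\circ)$.
\item Then, by (iv), $\vol(L^\circ\sm\XA)$ is negligible, and so is
$e(L^\circ,\XB)$.
\end{itemize}
Thus $e(L^+,\XB)=e(H,\XB)+e(L^\circ,\XB)$ is negligible. We fix $\gamma$ so small
in terms of $\eps$ that this contradicts Claim~\ref{cl:B}.
\end{proof}

\subsection{The two configurations}

We next turn the many edges given by Lemma~\ref{lem:rough} into minimum degree
conditions.

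\begin{definition}[\bf Configurations \confA\ and \confB]
Let $F$ be a non-empty subgraph of $G[L]$, let $A\subseteq V(F)$, and let $Q$ be
a spread matching. Suppose that
\begin{enumerate}[\rm(C1)]
\item $\deg_F(x)\ge\delta\deg(x)$ for every $x\in V(F)$,
\item $\row_Q(\N(x))\ge k^*+\eps^3\deg(x)$ for every $x\in A$,
\item every non-zero row sum or column sum of $Q$ is at least $\delta$, and
\item $\deg(v,A)\ge\delta k$ whenever $\row_Q(v)>0$.
\end{enumerate}
These objects form \emph{Configuration \confA} if $A=V(F)$. They form
\emph{Configuration \confB} if $F$ is bipartite with classes $A$ and $B$, and
there is a spread matching $M$, vanishing outside $S\times L$, for which
\[
\capa(x)\ge(1-2\eps)\deg(x)\ \text{ for }x\in A,\qquad
\capa(x)\ge\tfrac12(1-2\eps)\deg(x)\ \text{ for }x\in B .
\]
\end{definition}

\begin{lemma}\label{lem:conf}
Every tidy graph contains Configuration \confA\ or Configuration \confB.
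\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:rough}. In its first case, start with $F:=G[\XT]$ and
$A:=\XT$. In its second case, start with the bipartite graph $F$ between
$A:=\XA$ and $\XB\sm\XT$. Either way, $F$ has at least $\gamma kn$ edges. As long
as one of (C1)--(C4) fails, proceed as follows. If a vertex violates (C1) or
(C2), delete it from $F$ and from $A$. If a row or a column of $Q$ violates (C3)
or (C4), set it to zero. The matrix $M$ is not changed. It suffices to show that
some edge of $F$ survives.

Consider the sum
\[
\sum_{x\in A}\row_Q(\N(x))=\sum_{v\notin H}\row_Q(v)\deg(v,A).
\]
Zeroing a row or a column because of (C3) lowers it by at most $\delta k/\gamma$.
Zeroing a row because of (C4) lowers it by at most $\delta k$. There are at most
$2n$ such steps, so together they lower it by at most $2\delta kn/\gamma$.

A vertex $x$ deleted because of (C2) started in $\XT$. So $\row_Q(\N(x))$ dropped
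by at least $\eps^3\deg(x)$ while $x$ was in $A$. These vertices therefore have
volume at most $2\delta kn/(\gamma\eps^3)=\gamma kn/5$. The deletions because of
(C1) remove at most $\delta\vol(V)\le\gamma kn/5$ edges. In all, fewer than
$\gamma kn$ edges are lost.
\end{proof}

\section{Embedding trees}\label{sec:embed}

We work in the following setting.

\begin{setting}\label{setting}
The graph $G$ is tidy and contains Configuration \confA\ or \confB, given by $F$,
$A$, $Q$, and in the latter case also $B$ and $M$. The rooted tree $T$ has $k$
vertices and is cut as in Lemma~\ref{lem:tree}. In Configuration \confA, let
$\cS$ be the family of all shrubs. In Configuration \confB, let $\cS:=\cS_0$. Put
$m:=v(\cS)$ and $q:=1-\eps-m/k^*$.
\end{setting}

As $(1-\eps)k^*\ge(1+3\eps)k$ and $m\le k$, we have
\begin{equation}\label{eq:q}
qk^*\ge k-m+3\eps k\qquad\text{and}\qquad q\ge\eps .
\end{equation}

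\subsection{Overview of the embedding procedure}

The vertices of $W$ will go to $F$. For the shrubs of $\cS$ we prepare disjoint
copies, called tiles, all over $G$. Suppose that a rooted tree $R$ occurs $n_R$
times in $\cS$. We reserve a random set of density up to about $n_R/k^*$ for each
vertex of $R$, and use $Q$ to match these sets along the edges of $R$. The
densities add up to about $m/k^*<1$, so there is room for all shapes $R$ at once.
By (C2), every vertex of $A$ then sees the roots of $n_R$ tiles of shape $R$. So
it does not matter where in $A$ the seeds land, or how many shrubs each of them
carries. By (C4), we can return to $A$ from any vertex of even depth in a tile.
This settles Configuration \confA.

In Configuration \confB\ the end shrubs in $\cS_A\cup\cS_B$ remain. The tiles
avoid a random set $V_0$ of density $q$, which inherits a $q$-fraction of the
capacity of each vertex of $F$. This is enough to embed these shrubs greedily. We
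start with $\cS_B$, because the vertices of $B$ are only guaranteed half the
capacity.

\subsection{The tiles}

\begin{lemma}\label{lem:tiles}
Assume Setting~\ref{setting}. There are a set $V_0\subseteq V$ and a family of
vertex-disjoint rooted trees in $G-V_0$, called \emph{tiles}, with the following
properties.
\begin{enumerate}[\rm(a)]
\item If $n_R$ shrubs of $\cS$ are isomorphic to a rooted tree $R$, then every
$x\in A$ is adjacent to the roots of at least $n_R$ tiles isomorphic to $R$.
\item Every vertex of $F$ has at least $\eps\delta k/2$ $F$-neighbours in $V_0$.
Every vertex of even depth in a tile has at least $\eps\delta k/2$ neighbours in
$A\cap V_0$.
\item In Configuration \confB, every $v\in V$ satisfies
$M(v,V_0)=qM(v,V)+o(1)$ and $M(V_0,v)\le q+o(1)$. Also, for each $x\in V(F)$
there is an $M$-free set $C_x\subseteq\N(x)\cap V_0$ with
$\rho(C_x)\ge q\,\capa(x)-o(\deg(x))$.
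\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cR$ be a forest with one component for each isomorphism type of rooted tree
on at most $s$ vertices. Let $t=O(1)$ be its order, and put $\beta:=\eps/(st)$.
For a vertex $a$ in the component $R$ of $\cR$, set
\[
p_a:=\frac{n_R}{k^*}+(\depth(a)+1)\beta .
\]
Then $\sum_a p_a\le m/k^*+\eps=1-q$.

Huge vertices get the label $0$. Every other vertex $v$ independently gets
\begin{itemize}
\item the label $0$ with probability $q$,
\item the label $a\in V(\cR)$ with probability $p_a\row_Q(v)$ if $a$ has even
depth, and with probability $p_a\col_Q(v)$ if $a$ has odd depth,
\item a dummy label with the remaining probability.
\end{itemize}
Let $V_i$ be the set of vertices with label $i$. Define
\[
\omega(u,v):=\frac{Q(u,v)}{\row_Q(u)\col_Q(v)}
\]
if $Q(u,v)>0$, and $\omega(u,v):=0$ otherwise. By (C3), we have $\omega=O(1/k)$.

We apply Lemma~\ref{lem:split}. The test functions at $x$ are the constant $1$,
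the indicator functions of $A$ and of $\N_F(x)$, and the functions
$k\omega(x,\cdot)$ and $k\omega(\cdot,x)$. In Configuration \confB\ we add
$kM(x,\cdot)$, $kM(\cdot,x)$, and the function which equals $\rho$ on a fixed set
attaining $\capa(x)$ and is zero elsewhere. Fix an outcome given by the lemma.

The matrices $\omega$ and $M$ vanish on the rows and columns of $H$, and vertices
outside $H$ have degree $O(k)$. So the tested sums of entries of $\omega$ and of
$M$ are within $o(1)$ of their means. Property (c) now follows by computing
means.

If $a$ has even depth and $b$ has odd depth, then $\row_Q(u)>0$ for $u\in V_a$,
and $\col_Q(v)>0$ for $v\in V_b$. The mean of $\omega(u,V_b)$ is
$\sum_v\omega(u,v)p_b\col_Q(v)=p_b$, and likewise the mean of $\omega(V_a,v)$ is
$p_a$. So
\begin{equation}\label{eq:omega}
\omega(u,V_b)=p_b+o(1)\ \text{ for }u\in V_a,\qquad
\omega(V_a,v)=p_a+o(1)\ \text{ for }v\in V_b .
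\end{equation}

Now let $a$ be any vertex of $\cR$, and let $b$ be a child of $a$, so that
$p_b=p_a+\beta$. Weight the edges of $G$ between $V_a$ and $V_b$ by $\omega$,
taking as first argument the end whose label has even depth.
By~\eqref{eq:omega}, the total weight is at least $p_a+\beta/2$ at each vertex of
$V_a$, and at most $p_a+\beta/2$ at each vertex of $V_b$. Hence every subset of
$V_a$ has at least as many neighbours in $V_b$ as it has elements. By Hall's
theorem, $G$ contains a matching of $V_a$ into $V_b$. Fix such a matching for
each edge of $\cR$.

Let $a$ be the root of a component $R$. Following the matchings, each vertex of
$V_a$ extends to a copy of $R$. These copies are our tiles. They are pairwise
disjoint, because the matchings are injective and the sets $V_i$ are disjoint.
For $x\in A$, condition (C2) shows that the mean of $\deg(x,V_a)$ is
\[
p_a\row_Q(\N(x))\ge\Big(\frac{n_R}{k^*}+\beta\Big)\big(k^*+\eps^3\deg(x)\big)
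\ge n_R+\beta\eps^3\deg(x).
\]
The error is $o(\deg(x))$, so (a) holds.

Finally, by (C1) and~\eqref{eq:q}, each $x\in V(F)$ has at least
$(\eps\delta-o(1))\deg(x)$ $F$-neighbours in $V_0$, and $\deg(x)>k$. A vertex $v$
of even depth in a tile has $\row_Q(v)>0$, so it is not huge. By (C4), it has at
least $\eps\delta k-o(k)$ neighbours in $A\cap V_0$. This gives (b).
\end{proof}

\subsection{Embedding end shrubs greedily}

A rooted tree on at most $s$ vertices can be embedded greedily in any graph of
minimum degree at least $s$, with its root at any prescribed vertex. The next
lemma finds such a graph in the unused part of $G$.

\begin{lemma}\label{lem:peel}
Let $G$ be tidy, let $M$ be a spread matching, and let $U\subseteq V$ with
$|U|\le k$. Then there is a set $Z\subseteq V\sm U$ such that every vertex of
$G-U-Z$ has at least $s$ neighbours in this graph, and
\[
|Z\cap L|=O(1),\qquad M(Z,V\sm U)=O(1).
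\]
\end{lemma}

\begin{proof}
Starting from $G-U$, repeatedly delete a vertex whose current degree is less
than~$s$. Let $Z$ be the set of deleted vertices. At most $s|Z|$ edges of $G-U$
meet $Z$, so $e(Z,V\sm U)\le2s|Z|$.

On the other hand, each large vertex has at least $K-k\ge\eps k$ neighbours
outside $U$. Each small vertex has degree at least $\eps k$ by (T3), and
$e(S,U)\le2k|U|\le2k^2$ by (T2). Therefore
\[
\eps k|Z|-2k^2\le e(Z,V\sm U)\le2s|Z| .
\]
It follows that $|Z|=O(k)$, and so $e(Z,V\sm U)=O(k)$. Both $|Z\cap L|$ and
$M(Z,V\sm U)$ are at most $e(Z,V\sm U)/(\eps k)$.
\end{proof}

\begin{lemma}\label{lem:greedy}
Assume Setting~\ref{setting} with Configuration \confB, and let $V_0$ be as in
Lemma~\ref{lem:tiles}. Let $U\subseteq V$ with $|U|\le k$. Suppose that $x\in A$
and $|U\cap V_0|\le qk^*$, or that $x\in B$ and $|U\cap V_0|\le qk^*/2$. Then
every rooted tree on at most $s$ vertices has a copy in $G-U$ whose root is
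adjacent to $x$.
\end{lemma}

\begin{proof}
Take $Z$ from Lemma~\ref{lem:peel} and $C:=C_x$ from Lemma~\ref{lem:tiles}(c). We
are done if $C$ has a vertex outside $U\cup Z$. So suppose that
$C\subseteq U\cup Z$, and put $C':=C\cap Z\cap S$ and $U':=(U\cap V_0)\sm C$.

As $C$ is $M$-free and $C'\subseteq Z\cap V_0$, Lemma~\ref{lem:tiles}(c) gives
\[
q\rho(C')-o(\deg(x))\le M(C',V_0)\le M(Z,V\sm U)+M(V_0,U')
\le O(1)+(q+o(1))|U'| .
\]
Since $q\ge\eps$ and $|U'|\le k\le\deg(x)$, we get
$\rho(C')\le|U'|+o(\deg(x))$. Hence
\[
q\,\capa(x)-o(\deg(x))\le\rho(C)\le|C\cap U|+|Z\cap L|+\rho(C')
\le|U\cap V_0|+o(\deg(x)).
\]
If $x\in A$, this yields $|U\cap V_0|\ge q(1-3\eps)\deg(x)>qk^*$,
by~\eqref{eq:K}. If $x\in B$, it yields $|U\cap V_0|>qk^*/2$ in the same way.
Both contradict our assumption.
\end{proof}

\subsection{Main embedding lemma}

\begin{lemma}\label{lem:embed}
In Setting~\ref{setting}, the tree $T$ is a subgraph of $G$.
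\end{lemma}

\begin{proof}
Take $V_0$ and the tiles from Lemma~\ref{lem:tiles}. The embedding has two
stages.

\smallskip\noindent\emph{Stage 1.}
The set $W$ and the shrubs of $\cS$ form a subtree of $T$. We embed it from the
root downwards, one vertex of $W$ or one shrub at a time. Each shrub is mapped
isomorphically onto a tile. The set $W$ is mapped to $V(F)\cap V_0$, with $W_A$
going to $A$, and in Configuration \confB\ with $W_B$ going to $B$. So fewer than
$\eps\delta k/2$ vertices of $V_0$ are used in this stage.

By Lemma~\ref{lem:tiles}(b), the set $V_0$ meets $A$, and in Configuration
\confB\ it also meets $B$. So we can place the root of $T$. Each later step is of
one of three kinds.
\begin{itemize}
\item \emph{A vertex of $W$ whose parent is in $W$.} By Lemma~\ref{lem:tiles}(b),
the image of the parent has an unused $F$-neighbour in $V_0$, and we take it. In
Configuration \confB\ it lies in the correct class of $F$.
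\item \emph{A shrub of $\cS$.} Its seed is mapped to a vertex $x\in A$, because
$A=V(F)$ in Configuration \confA, and by Lemma~\ref{lem:tree}(b) in Configuration
\confB. If the shrub is isomorphic to $R$, then fewer than $n_R$ tiles isomorphic
to $R$ have been used. By Lemma~\ref{lem:tiles}(a), an unused one has its root
adjacent to $x$, and we take it.
\item \emph{A vertex of $W$ whose parent is in a shrub.} As noted after
Lemma~\ref{lem:tree}, the vertex lies in $W_A$, and its parent has even depth in
the shrub. By Lemma~\ref{lem:tiles}(b), the image of the parent has an unused
neighbour in $A\cap V_0$, and we take it.
\end{itemize}
In Configuration \confA\ this embeds all of $T$.

\smallskip\noindent\emph{Stage 2.}
In Configuration \confB\ we add the shrubs of $\cS_B$, and then those of $\cS_A$,
one by one. Each time we apply Lemma~\ref{lem:greedy}, where $x$ is the image of
the seed and $U$ is the set of vertices used so far. The shrubs of $\cS_0$ were
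embedded outside $V_0$, and $k-m=|W|+v(\cS_A)+v(\cS_B)$. While we treat $\cS_B$,
we have $x\in B$ and
\[
|U\cap V_0|\le|W|+v(\cS_B)\le\tfrac12(k-m+|W|)\le\tfrac12qk^* ,
\]
by Lemma~\ref{lem:tree}(a),(d) and~\eqref{eq:q}. While we treat $\cS_A$, we have
$x\in A$ and $|U\cap V_0|\le k-m\le qk^*$. So Lemma~\ref{lem:greedy} applies at
every step.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $\alpha>0$ be given. Choose the constants as in Section~\ref{ssec:not}, and
let $k$ be large in terms of $\alpha$. Suppose that a graph satisfies the
hypothesis of the theorem, but does not contain some tree $T$ on $k$ vertices. By
Lemma~\ref{lem:tidy} it has a tidy subgraph $G$. By Lemma~\ref{lem:conf}, the
graph $G$ contains Configuration \confA\ or \confB. Root $T$ arbitrarily and cut
it using Lemma~\ref{lem:tree}. We are now in Setting~\ref{setting}, and
Lemma~\ref{lem:embed} gives $T\subseteq G$, a contradiction. \qed

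\section{Concluding remarks}

The proof gives $k_0\le\exp(\alpha^{-O(1)})$. Indeed, $1/\gamma$, $1/\delta$ and
$s$ can be taken polynomial in $1/\alpha$, the forest $\cR$ has order
$t\le s4^s$, and every $o(1)$ above is at most $k^{-1/3}$ times a polynomial in
$t$ and $1/\alpha$. The slack in the degrees is used throughout, so the argument
does not settle Conjecture~\ref{conj} itself.

\end{document}
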